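\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\xb}{\bar{\mathbf{x}}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\od}{\mathrm{o}}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\U}{\langle U\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Exp}{Exp}
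\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mob}{mob}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\codim}{codim}

\title[Face algebras of the classical reflection arrangements]{Invariant theory for the face algebras of the classical reflection arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Commins found the composition factors of each isotypic subspace of the face algebra of the braid arrangement, as a module for Solomon's descent algebra, and asked for the analogue in type $B$. We solve the problem in types $B$ and $D$ by product formulas over Lyndon words.

One special case is a combinatorial rule for the Cartan invariants of the descent algebra of type $D$. Another settles the remaining cases of the Lehrer--Solomon conjecture on the cohomology of Coxeter arrangements, and of its refinement by Douglass, Pfeiffer and R\"ohrle. With earlier work, both conjectures now hold for every finite Coxeter group.
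\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite Coxeter group. The faces of its reflection arrangement form a monoid, and $W$ acts by automorphisms on the monoid algebra $A$, the \emph{face algebra}. Bidigare \cite{Bid} identified the invariant subalgebra $A^W$ with the opposite of Solomon's descent algebra. Every $W$-isotypic subspace of $A$ is therefore a module for the descent algebra.

Commins \cite{Com} computed the composition factors of these modules for the symmetric group. Her answer is a product over Lyndon words. It contains the Cartan invariants of Garsia and Reutenauer \cite{GR} and the higher Lie characters as special cases. For other groups she reduced the problem to the homology of intervals in the lattice of flats, and asked for a formula in type $B$ \cite[Question 6.4]{Com}. Commins and Steinberg \cite{CS} have since extended the reduction to a large class of left regular bands. We know of no earlier formula for the resulting multiplicities in type $B$ or $D$.

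Two special cases have a longer history. The first is the trivial isotypic subspace, which gives the Cartan invariants of the descent algebra. N.~Bergeron \cite{Ber} found these in type $B$, and Pfeiffer's quiver presentations \cite{Pfe} determine them for the dihedral and exceptional groups. This leaves type $D$.

The second is the span of the chambers. Lehrer and Solomon \cite{LS} conjectured in 1986 that the cohomology of the complexified arrangement complement is a sum of representations induced from linear characters of centralizers, one for each conjugacy class of $W$. Douglass, Pfeiffer and R\"ohrle \cite{DPR1} refined the conjecture so that it also describes the span of the chambers. The refinement is known for symmetric groups \cite{DPR1}, dihedral groups \cite{DPR2}, and, by computer, all groups of rank at most eight \cite{BDPR}. In type $B$ there are related decompositions: Douglass \cite{Dou} uses other inducing subgroups, and Douglass and Tomlin \cite{DT} treat the group algebra through the Mantaci--Reutenauer algebra. To our knowledge the two conjectures have remained open for $B_n$ and $D_n$ with $n>8$.

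We study the question that contains both cases.

\begin{question}\label{q:main}
For $W$ of type $B$ or $D$, what are the composition factors of each $W$-isotypic subspace of $A$ as a module for the descent algebra?
\end{question}

The following statement summarizes Theorems \ref{thm:main} and \ref{thm:split}. The notation is explained in Section \ref{sec:answer}.

\begin{thm}\label{thm:informal}
The isotypic subspaces of the face algebras of $B_n$ and $D_n$ are direct sums of descent algebra modules labelled by partitions $\mu$. The multiplicities of the simple module $M_\lambda$ in these summands are given by the Schur expansion of the coefficient of $\y_\lambda\z_\mu$ in
\[
\cG^B=\sum_{q\ge0}h_q(\x)\prod_{\text{Lyndon }w}\Phi_w
\qquad\text{and}\qquad
\cG^D=\Big(\Psi+\Phi_1\sum_{q\ge2}h_q(\x)\Big)\prod_{\text{Lyndon }w\ne1}\Phi_w ,
\]
respectively. Here
\[
\Phi_w=\sum_{\rho,\tau}\y_{\rho\cdot|w|}\,\z_w^{|\rho|+|\tau|}\,L^B_{\rho,\tau}[h_w^\od;h_w^\ev],
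\qquad
\Psi=\sum_{\rho,\tau:\ \ell(\tau)\text{ even}}\y_\rho\, z_1^{|\rho|+|\tau|}\,L^D_{\rho,\tau}.
\]
In type $D$, two further products separate the labels and characters that split on passing from $B_n$ to $D_n$.
\end{thm}

Every term of $\cG^B$ and $\cG^D$ is the characteristic of a genuine representation. The trivial character yields the Cartan invariants in type $D$ (Corollary \ref{cor:cartan}), so these are now determined in every finite type. The case $\mu=1^n$ completes the proof of the conjectures of Lehrer--Solomon and Douglass--Pfeiffer--R\"ohrle (Theorem \ref{thm:LS}).

One would like a cancellation-free formula for every finite Coxeter group. We do not obtain one for the six exceptional groups, apart from the span of the chambers. For them we give a uniform formula that involves signs (Proposition \ref{prop:uniform}).

\medskip
\noindent\textbf{Outline of paper.} Section \ref{sec:background} collects background. Section \ref{sec:refine} turns Question \ref{q:main} into a question about characters. Section \ref{sec:answer} states the main theorem, with examples and the two special cases. Section \ref{sec:proof} contains the proofs, and Section \ref{sec:general} treats the other Coxeter types.

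\section{Background}\label{sec:background}

\subsection{Face algebras and descent algebras}

Let $\cA$ be a finite set of linear hyperplanes in a real vector space $V$. Its \emph{faces} are the relatively open cones into which it cuts $V$, and its \emph{flats} are the intersections of subsets of $\cA$. The \emph{support} $\sigma(F)$ of a face is its linear span. The product $F'F$ is the face entered by moving a short distance from a point of $F'$ towards a point of $F$. We write $\cF$ for this monoid and $A=\C\cF$. A \emph{symmetry} is a linear map of finite order that permutes $\cA$. For flats $Y\subseteq X$, let $\cA^X_Y$ be the arrangement in $X/Y$ cut out by the hyperplanes that contain $Y$ but not $X$.

Let $e_X$ be the average of the faces with support $X$, and define recursively
\[
E_X=e_X\Big(1-\sum_{Z\supsetneq X}E_Z\Big).
\]
Clearly $g(E_X)=E_{gX}$ for every symmetry $g$. We use the following facts, due to Bidigare and Saliola; see \cite[\S5]{Sal} and \cite[Chapters 9 and 11]{AM}.
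\begin{enumerate}
\item[(E1)] The $E_X$ form a complete family of primitive orthogonal idempotents of $A$.
\item[(E2)] For each flat $Z$ there is an algebra map $\pi_Z:A\to\C$ with $\pi_Z(F)=1$ if $F\subseteq Z$ and $\pi_Z(F)=0$ otherwise. The common kernel of these maps is the radical of $A$, and $\pi_Z(E_X)=\delta_{Z,X}$.
\item[(E3)] If $F\not\subseteq X$ then $FE_X=0$. The elements $FE_X$ with $\sigma(F)=X$ form a basis of $AE_X$.
\end{enumerate}

Now let $\cA$ be the reflection arrangement of $W$, and write $[X]$ for the $W$-orbit of a flat. The orbit sums $E_{[X]}$ form a complete family of primitive orthogonal idempotents of $A^W$ \cite{Sal}. The simple $A^W$-module $M_{[Y]}$ is the restriction of $\pi_Y$, and its projective cover is $P_{[Y]}=A^WE_{[Y]}$. By Bidigare's theorem these are right modules for the descent algebra.

\subsection{The arrangements of types $B$ and $D$}

Let $B_n$ be the group of signed permutations of the coordinates $v_1,\dots,v_n$, and let $D_n$ be the subgroup with an even number of sign changes. The arrangement of $D_n$ consists of the hyperplanes $v_i=\pm v_j$. That of $B_n$ also contains the hyperplanes $v_i=0$. We allow all $n\geq0$. The group $B_n$ acts on both arrangements, and we use this larger action in type $D$ as well.

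A flat has a \emph{zero block} of vanishing coordinates. The other coordinates are partitioned into \emph{blocks}, on each of which they agree up to prescribed signs. The \emph{shape} of the flat is the partition $\mu$ of block sizes, so the zero block has size $n-|\mu|$. Shapes label the $B_n$-orbits of flats. All $\mu$ with $|\mu|\le n$ occur in type $B$, and those with $|\mu|\neq n-1$ occur in type $D$. Let $E_\mu$ be the sum of the $E_X$ over the flats of shape $\mu$.

In type $D$, call $\mu$ \emph{split} if $|\mu|=n>0$ and all its parts are even. The flats of a split shape form two $D_n$-orbits $\mu+$ and $\mu-$, distinguished by the sign of $v_1\cdots v_n$ at a generic point. The flats of any other shape form one $D_n$-orbit.

\subsection{Representations of hyperoctahedral groups}\label{sec:ch}

Let $U=U_0\oplus U_1$ be a complex vector space with both summands of large finite dimension. Let $\iota$ act by $1$ on $U_0$ and by $-1$ on $U_1$. Then $B_n$ acts on $U^{\otimes n}$: permutations permute the factors, and the $i$th sign change applies $\iota$ to the $i$th factor. For a subgroup $K\le B_n$ and a $K$-module $N$, put
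\[
N\U=(N\otimes U^{\otimes n})^K .
\]
The \emph{characteristic} $\ch N$ is the trace on $N\U$ of the diagonal matrix with eigenvalues $\x=(x_1,x_2,\dots)$ on $U_0$ and $\xb=(\bar x_1,\bar x_2,\dots)$ on $U_1$. Explicitly,
\begin{equation}\label{eq:ch}
\ch N=\frac1{|K|}\sum_{g\in K}\tr(g\mid N)\,p_g ,
\end{equation}
where $p_g$ has a factor $a_d=p_d(\x)+p_d(\xb)$ for each positive $d$-cycle of $g$ and a factor $b_d=p_d(\x)-p_d(\xb)$ for each negative $d$-cycle.

The irreducible character $\chi^{\nu,\kappa}$ of $B_n$ has characteristic $s_\nu(\x)s_\kappa(\xb)$ \cite[Chapter I, Appendix B]{Mac}. The trivial character corresponds to $h_n(\x)$, and the linear character $\delta$ with kernel $D_n$ corresponds to $h_n(\xb)$. On restriction to $D_n$, the characters $\chi^{\nu,\kappa}$ and $\chi^{\kappa,\nu}$ agree and are irreducible if $\nu\ne\kappa$. The character $\chi^{\nu,\nu}$ splits as $\chi^{\nu,+}+\chi^{\nu,-}$.

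We use three standard rules, which follow from Frobenius reciprocity and from taking invariants in stages.
\begin{itemize}
\item Inducing $N$ to a larger subgroup of $B_n$ does not change $N\U$.
\item Outer tensor products of modules give tensor products of the spaces $N\U$.
\item For the $K\wr S_m$-module $N^{\otimes m}$ we have $N^{\otimes m}\U=\Sym^m(N\U)$. Twisting by the sign of $S_m$ replaces $\Sym^m$ by $\bigwedge^m$.
\end{itemize}

\section{Refining the question}\label{sec:refine}

\subsection{Reduction to characters}

For an irreducible character $\chi$ of $W$, the isotypic subspace $A^\chi$ is the direct sum of the $A^W$-modules $(AE_{[X]})^\chi$, and
\begin{equation}\label{eq:mult}
\big[(AE_{[X]})^\chi:M_{[Y]}\big]=\chi(1)\,\big\langle\chi,\ E_{[Y]}AE_{[X]}\big\rangle ;
\end{equation}
see \cite[\S6.1]{Com}. So we must find the characters of the spaces $E_{[Y]}AE_{[X]}$.

The next lemma is the character form of Saliola's description of $E_YAE_X$ by poset cohomology \cite{Sal}; see also \cite{AM,Com,CS}. We include a direct proof because we need it for symmetries outside $W$. Write $X^g$ for the fixed space of $g$ in $X$, and $\mob_g$ for the M\"obius function of the poset of $g$-stable flats under inclusion.

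\begin{lemma}\label{lem:trace}
We have $E_YAE_X=0$ unless $Y\subseteq X$. If a symmetry $g$ stabilizes $Y\subseteq X$, then
\[
\tr(g\mid E_YAE_X)=(-1)^{\dim (X/Y)^g}\mob_g(Y,X).
\]
\end{lemma}

\begin{proof}
The first claim holds because $E_Y\in e_YA$, and $e_YAE_X=0$ for $Y\not\subseteq X$ by (E3).

Let $c(Y,X)$ be the number of $g$-stable chambers of $\cA^X_Y$. If $\sigma(F')=Y$ and $\sigma(F)=X$, then $F'\cdot gF$ is the unique face with support $X$ that has $F'$ in its closure and lies over the same chamber of $\cA_Y^X$ as $gF$. By (E3), the operator $F'g$ therefore has trace $c(Y,X)$ on $AE_X$, and so does $e_Yg$. By (E2), the element $e_Y-\sum_{Z\supseteq Y}E_Z$ lies in the radical. It is fixed by $g$, so its product with $g$ acts nilpotently. Hence
\begin{equation}\label{eq:rec}
c(Y,X)=\sum_{Y\subseteq Z\subseteq X}\tr(g\mid E_ZAE_X),
\end{equation}
where here and below we sum over $g$-stable flats.

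A face meets the fixed space of $g$ if and only if it is $g$-stable. So the $g$-stable faces of $\cA_Y^Z$ cut $(Z/Y)^g$ into relatively open cones, and a face with support $Z'/Y$ gives a cone of dimension $\dim(Z'/Y)^g$. Taking Euler characteristics with compact support gives
\[
\sum_{Y\subseteq Z'\subseteq Z}(-1)^{\dim Z'^g}c(Y,Z')=(-1)^{\dim Z^g}.
\]
By M\"obius inversion, $c(Y,X)=\sum_{Y\subseteq Z\subseteq X}(-1)^{\dim (X/Z)^g}\mob_g(Z,X)$. Comparing this with \eqref{eq:rec} proves the lemma, by downward induction on $Y$.
\end{proof}

\begin{cor}\label{cor:local}
The character of $E_YAE_X$ depends only on the action on $\cA^X_Y$, and has the following properties.
\begin{enumerate}
\item[(i)] A symmetry that acts as $-1$ on $X/Y$ acts on $E_YAE_X$ as $(-1)^{\dim X/Y}$.
\item[(ii)] If $\cA^X_Y$ is a product of arrangements, then $E_YAE_X$ is the tensor product of the corresponding spaces for the factors. Symmetries that permute the factors permute the tensor factors without signs.
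\end{enumerate}
\end{cor}

\begin{proof}
For (i), note that $(-1)^{\dim(X/Y)^g}=(-1)^{\dim X/Y}\det(g\mid X/Y)$ and that $-1$ stabilizes every flat. For (ii), both the sign and the M\"obius function in Lemma \ref{lem:trace} are multiplicative over the cycles of $g$ on the factors. A cycle of length $k$ contributes the value for $g^k$ on one factor. The trace on a tensor product obeys the same rule.
\end{proof}

\subsection{Passing from $B_n$ to $D_n$}

In type $D$, if neither $\lambda$ nor $\mu$ is split, the space in \eqref{eq:mult} is the restriction of the $B_n$-module $E_\lambda AE_\mu$. Otherwise
\[
E_\lambda AE_\mu=N^+_{\lambda\mu}\oplus N^-_{\lambda\mu},
\]
where $N_{\lambda\mu}^\pm$ is obtained by giving the sign $\pm$ to each split label. There are no mixed terms, because nested split flats have the same sign.

A sign change interchanges the two summands, so $E_\lambda AE_\mu=\Ind_{D_n}^{B_n}N^+_{\lambda\mu}$. By Frobenius reciprocity, $\ch(E_\lambda AE_\mu)$ gives the multiplicity in $N^\pm_{\lambda\mu}$ of each $\chi^{\nu,\kappa}$ with $\nu\neq\kappa$. It also gives the sum of the multiplicities of $\chi^{\nu,+}$ and $\chi^{\nu,-}$. Their difference is recorded by
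\[
\Delta(N)=\sum_{\nu\vdash n/2}\langle N,\ \chi^{\nu,+}-\chi^{\nu,-}\rangle\, s_\nu(t_1^2,t_2^2,\dots),
\]
and $\Delta(N^-_{\lambda\mu})=-\Delta(N^+_{\lambda\mu})$.

To compute $\Delta$, take $U_0=U_1$, let $t$ be the diagonal matrix with eigenvalues $\bt=(t_1,t_2,\dots)$, and define $\theta\in GL(U)$ by $\theta(u_0,u_1)=(tu_1,tu_0)$. Since $\theta\iota=-\iota\theta$, the action of $\theta$ on $U^{\otimes n}$ commutes with $D_n$ and anticommutes with the other coset.

\begin{lemma}\label{lem:delta}
For a suitable labelling of the characters $\chi^{\nu,\pm}$, which we fix from now on, $\Delta(N)=\tr(\theta\mid N\U)$ for every $D_n$-module $N$.
\end{lemma}

\begin{proof}
Schur--Weyl duality gives $U^{\otimes n}=\bigoplus\chi^{\nu,\kappa}\otimes\mathbb S_\nu(U_0)\otimes\mathbb S_\kappa(U_1)$. The map $\theta$ interchanges the summands $(\nu,\kappa)$ and $(\kappa,\nu)$, so only $\nu=\kappa$ contributes to the trace. When $t=1$, conjugation by $\theta$ swaps the factors of $GL(U_0)\times GL(U_1)$. By Schur's lemma, $\theta$ then acts on the summand $(\nu,\nu)$ as $J\otimes\mathrm{flip}$ for an involution $J$. This $J$ commutes with $D_n$ and anticommutes with the other coset. Its $\pm1$-eigenspaces are thus the two constituents of $\chi^{\nu,\nu}$, and we label them $\chi^{\nu,\pm}$. For general $t$, the trace of $\mathrm{flip}\circ(t\otimes t)$ is $s_\nu(t_1^2,t_2^2,\dots)$. The lemma follows because the characters of $D_n$ are real.
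\end{proof}

Question \ref{q:main} has become the following.

\begin{question}
What is $\ch(E_\lambda AE_\mu)$ in types $B$ and $D$, and what is $\Delta(N^+_{\lambda\mu})$?
\end{question}

\section{Our answer}\label{sec:answer}

\subsection{Higher Lie characters and Lyndon words}

If $f$ is a series with nonnegative integer coefficients, the plethysm $G[f]$ substitutes the monomials of $f$, with multiplicity, for the variables of the symmetric function $G$. If $G$ is symmetric in $\x$ and in $\xb$, then $G[f;\bar f]$ substitutes the monomials of $f$ for $\x$ and those of $\bar f$ for $\xb$. Put $\Exp[f]=\sum_{m\ge0}h_m[f]$, the product of $(1-u)^{-1}$ over the monomials $u$ of $f$. Then $\Exp[f+f']=\Exp[f]\Exp[f']$.

Write $\mob$ for the number-theoretic M\"obius function. The Lie symmetric function $L_m=\frac1m\sum_{d\mid m}\mob(d)p_d^{m/d}$ is the Frobenius characteristic of the representation of $S_m$ induced from a faithful linear character of the cyclic group $C_m$. It satisfies \cite[Chapter 8]{Reu}
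\begin{equation}\label{eq:pbw}
\Exp\Big[\sum_{m\geq1}L_m\Big]=\frac1{1-h_1}.
\end{equation}

Write $L_m(\x,\xb)=L_m^\od+L_m^\ev$, where the two parts have odd and even total degree in $\x$. This splitting goes back to the work of F.~and N.~Bergeron on the descent algebra of type $B$ \cite{BB,Ber}. For partitions $\rho,\tau$, with $m_i(\cdot)$ the number of parts equal to $i$, define
\[
L^B_{\rho,\tau}=\prod_{i\geq1}h_{m_i(\rho)}[L_i^\od]\;h_{m_i(\tau)}[L_i^\ev],
\qquad
L^D_{\rho,\tau}=\prod_{i\geq1}h_{m_i(\rho)}[L_i^\od]\;e_{m_i(\tau)}[L_i^\od].
\]

A \emph{Lyndon word} is a nonempty word in the positive integers that is lexicographically smaller than each of its nontrivial rotations. Every word factors uniquely as a weakly decreasing product of Lyndon words. For a word or partition $w$, let $\ell(w)$ be its length and $|w|$ its sum, and put $\y_w=\prod_i y_{w_i}$, $\z_w=\prod_i z_{w_i}$ and $h_w=\prod_i h_{w_i}$. The partition $\rho\cdot k$ has the parts of $\rho$ multiplied by $k$.

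Call a monomial in $\x,\xb,\z$ \emph{odd} or \emph{even} according to the parity of its degree in $\xb$ plus its degree in $\z$. Define $h_w^\od$ and $h_w^\ev$ by requiring that $\z_wh_w^\od$ and $\z_wh_w^\ev$ be the odd and even parts of $\z_wh_w(\x,\xb)$. For instance, $h_1^\od=h_1(\x)$ and $h_1^\ev=h_1(\xb)$. The series $\Phi_w$ and $\Psi$ of Theorem \ref{thm:informal} are now defined. Their sums run over all pairs of partitions, possibly empty, with $\ell(\tau)$ even in the case of $\Psi$.

\subsection{The main theorem}

For $T\in\{B,D\}$, let $\cF(T_n)$ be the face monoid of $T_n$, and put
\[
\cG^T=\sum_{n\ge0}\ \sum_{\text{shapes }\lambda,\mu}\y_\lambda\z_\mu\,\ch\big(E_\lambda\,\C\cF(T_n)\,E_\mu\big).
\]
The degree in $\x,\xb$ records $n$.

\begin{thm}\label{thm:main}
We have
\[
\cG^B=\sum_{q\ge0}h_q(\x)\prod_{\text{Lyndon }w}\Phi_w,
\qquad
\cG^D=\Big(\Psi+\Phi_1\sum_{q\ge2}h_q(\x)\Big)\prod_{\text{Lyndon }w\ne1}\Phi_w .
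\]
\end{thm}

As in type $A$, expanding these terms into Schur functions involves Thrall's problem and plethysm coefficients, and we leave them in this form.

For the split labels, let $f$ be a homogeneous symmetric function of even degree. With $\mathrm i=\sqrt{-1}$ and powers of $\bt$ taken entrywise, put
\[
\Omega_k(f;u)=\exp\sum_{r\ge1}\frac{u^r}{2r}\Big(f\big(\bt^r,(-\bt)^r\big)+(-1)^kf\big((\mathrm i\bt)^r,-(\mathrm i\bt)^r\big)\Big).
\]
When $m|w|$ is even, set
\[
\Omega^\od_{w,m}=\Omega_{m\ell(w)+1}\big(L_m[h_w];\,y_{m|w|}\z_w^m\big),\qquad
\Omega^\ev_{w,m}=\Omega_{m\ell(w)}\big(L_m[h_w];\,\z_w^m\big).
\]

\begin{thm}\label{thm:split}
In type $D$, with sums over all $n>0$ and products over Lyndon words $w$ and integers $m\geq1$,
\begin{align}
1+\sum_{\lambda\text{ split}}\ \sum_\mu\y_\lambda\z_\mu\,\Delta(N^+_{\lambda\mu})&=\prod_{m|w|\text{ even}}\Omega^\od_{w,m},\label{eq:split1}\\
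1+\sum_{\mu\text{ split}}\ \sum_\lambda\y_\lambda\z_\mu\,\Delta(N^+_{\lambda\mu})&=\prod_{\text{all letters of $w$ even}}\Omega^\od_{w,m}\,\Omega^\ev_{w,m}.\label{eq:split2}
\end{align}
\end{thm}

\subsection{Examples of the main theorem}

Abbreviate $s_\nu(\x)$ and $s_\nu(\xb)$ to $s_\nu$ and $\bar s_\nu$.

\begin{example}
Take $D_3$ and $\mu=(2,1)$. The relevant factors are
\[
\Psi=1+y_1z_1s_1+\cdots,\qquad
\Phi_2=1+z_2\big(y_2(s_2+\bar s_2)+s_1\bar s_1\big)+\cdots,
\]
and $\Phi_{12}=1+z_1z_2(y_3h_{12}^\od+h_{12}^\ev)+\cdots$. The coefficient of $z_1z_2$ in degree three is
\begin{multline*}
\y_{21}(s_3+s_{21}+s_1\bar s_2)+y_1(s_2+s_{11})\bar s_1\\
+y_3\big(\bar s_3+\bar s_{21}+(2s_2+s_{11})\bar s_1\big)+\big(s_3+s_{21}+s_1(2\bar s_2+\bar s_{11})\big).
\end{multline*}
Under $D_3\cong S_4$, the shapes $21,\,1,\,3,\,\emptyset$ become $211,\,22,\,31,\,4$. The characters $\chi^{3,\emptyset}$, $\chi^{21,\emptyset}$, $\chi^{2,1}$, $\chi^{11,1}$ become $\chi^4$, $\chi^{22}$, $\chi^{31}$, $\chi^{211}$. We recover the column computed in \cite[\S4.3]{Com}.
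\end{example}

\begin{example}
Take $D_4$, $\mu=(2,2)$ and $\lambda=\emptyset$. The two theorems give
\[
\ch(E_\emptyset AE_{22})=2s_2\bar s_2+s_{11}\bar s_{11}+s_{31}+\bar s_{31}+s_2\bar s_{11}+s_{11}\bar s_2
\]
and $\Delta(N^+_{\emptyset,22})=s_{11}(t_1^2,t_2^2,\dots)$. So $N^+_{\emptyset,22}$ has character $\chi^{2,+}+\chi^{2,-}+\chi^{11,+}+\chi^{31,\emptyset}+\chi^{2,11}$.
\end{example}

\subsection{The trivial character: Cartan invariants}

Factor a composition $\alpha$ into weakly decreasing Lyndon words. Let $\type_1(\alpha)$ be the partition formed by the sums of those factors that have odd length. Let $\type_2(\alpha)$ be formed in the same way from the factors with an odd number of even letters. Write $\alpha\sim\mu$ if $\alpha$ is a rearrangement of $\mu$, and put
\begin{align*}
c_{\lambda\mu}&=\#\{\alpha\sim\mu:\type_1(\alpha)=\lambda\},\\
c'_{\lambda\mu}&=\#\{\alpha\sim\mu:\type_2(\alpha)=\lambda\text{ and $\alpha$ does not end in }1\}.
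\end{align*}

\begin{cor}\label{cor:cartan}
Let $\lambda,\mu$ be shapes of $D_n$. If neither is split, then
\[
[P_\mu:M_\lambda]=\begin{cases}c_{\lambda\mu}+c'_{\lambda\mu}&\text{if }|\mu|=n,\\ c_{\lambda\mu}&\text{if }|\mu|<n.\end{cases}
\]
If at least one is split, the Cartan invariant is $c_{\lambda\mu}$ for every choice of signs, except that it is $0$ when both are split and the signs differ.
\end{cor}

\begin{proof}
We find the multiplicity of the trivial character of $B_n$ by setting all of $\x,\xb$ except $x_1$ to zero, and that of $\delta$ by keeping only $\bar x_1$. In both cases $\z_wh_w$ becomes a single monomial $u_w$. Since $L_m$ vanishes on a single variable for $m>1$, the factor $\Phi_w$ becomes $(1-y_{|w|}u_w)^{-1}$ if $u_w$ is odd and $(1-u_w)^{-1}$ if it is even.

In the first case $u_w$ has the parity of $\ell(w)$, and $\Psi$ becomes $\Phi_1$. Unique factorization into Lyndon words gives the multiplicity $c_{\lambda\mu}$.

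In the second case $u_w$ has the parity of $\ell(w)+|w|$, which is that of the number of even letters of $w$. The terms with $q\geq2$ vanish, and $\Psi$ becomes $1$. So $|\mu|=n$, and we count the words that do not have $1$ as a Lyndon factor. These are the words that do not end in $1$, so the multiplicity is $c'_{\lambda\mu}$.

If neither shape is split, the $D_n$-invariants are the sum of these two isotypic parts. Otherwise the $D_n$-invariants of $N^\pm_{\lambda\mu}$ have the same dimension as the $B_n$-invariants of $E_\lambda AE_\mu$.
\end{proof}

In type $B$ the same specialization gives $[P_\mu:M_\lambda]=c_{\lambda\mu}$; these are the invariants first computed by N.~Bergeron \cite{Ber}.

\begin{example}
For $D_4$ and $\mu=(2,1,1)$, the factorizations $(2)(1)(1)$, $(12)(1)$ and $(112)$ have $\type_1$ equal to $211$, $1$ and $4$. Only the last does not end in $1$, and its $\type_2$ is the split shape $4$. So $P_{211}$ has composition factors $M_{211}$, $M_1$, $M_{4+}$ and $M_{4-}$. The last three are permuted by triality.
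\end{example}

\subsection{The chambers: the Lehrer--Solomon conjecture}

The module $AE_V$ is the span of the chambers. It can be identified with $\C W$, on which the descent algebra acts by right multiplication \cite[Theorem 8]{Bro}. Since complete families of primitive idempotents are conjugate, $E_{[Y]}AE_V$ is isomorphic to the summand of $\C W$ studied in \cite{DPR1,BDPR}.

Let $\mathcal M$ be the complement of the complexified arrangement. There is a decomposition $H^p(\mathcal M;\C)=\bigoplus_{\codim Y=p}\OS_Y$, and an element $g$ stabilizing $Y$ has trace $(-1)^{\codim Y}\mob_g(Y,V)$ on $\OS_Y$ \cite{OS}. By Lemma \ref{lem:trace}, we have the known isomorphism
\begin{equation}\label{eq:os}
\OS_Y\cong E_YAE_V\otimes\det\nolimits_{V/Y}
\end{equation}
of modules for the stabilizer of $Y$. Write $\OS_{[Y]}$ for the sum over the orbit of $Y$.

\begin{thm}\label{thm:LS}
Let $W$ be any finite Coxeter group, and let $c$ run over representatives of its conjugacy classes. There are linear characters $\varphi_c$ of the centralizers $C_W(c)$ such that, for every orbit $[Y]$,
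\[
E_{[Y]}AE_V\cong\bigoplus_{c:\,V^c\in[Y]}\Ind_{C_W(c)}^W\varphi_c,
\qquad
\OS_{[Y]}\cong\bigoplus_{c:\,V^c\in[Y]}\Ind_{C_W(c)}^W\big(\varphi_c\otimes\det\nolimits_{V/V^c}\big).
\]
In particular, $H^p(\mathcal M;\C)$ is a sum of representations induced from linear characters of centralizers, one for each class with $\codim V^c=p$.
\end{thm}

This is the conjecture of \cite{DPR1}, and its last sentence is the conjecture of \cite{LS}. Our contribution is types $B$ and $D$, proved in Section \ref{sec:centralizers}. The choice of linear characters is guided by the formulas proposed in \cite[\S3]{BDPR}, and in type $B$ we use exactly those characters.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Outline of proof}

In Step 1 we factor out the blocks of $Y$, which contribute only terms of type $A$. One unknown factor remains, coming from the zero block, and it does not involve $\y$. In Step 2 we set $\y=1$ and find this factor by counting faces. In Step 3 we sort the result by Lyndon words and remove the one minus sign that arises in type $D$. Theorem \ref{thm:split} follows by repeating Steps 1 and 2 for the trace of $\theta$. We prove Theorem \ref{thm:LS} last.

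Put $\sh=\sum_{i\ge1}z_ih_i(\x,\xb)$ and $\sL=\sum_{m\ge1}L_m[\sh]$. Let $\sL_d$ be the part of $\sL$ of degree $d$ in $\x,\xb$. Superscripts $\od$ and $\ev$ on these series denote their odd and even parts. Our input from type $A$ is the following result.

\begin{prop}[{Commins \cite[Proposition 5.1 and \S5.3]{Com}}]\label{prop:typeA}
Let $\C\cF_d$ be the face algebra of the braid arrangement in $\mathbb R^d$, and let $E_\eta$ be its idempotent for the set partitions with block sizes $\eta\vdash d$. Then
\[
\sum_{d\geq1}\sum_{\eta\vdash d}\z_\eta\,\ch_{S_d}\big(E_{(d)}\C\cF_dE_\eta\big)=\sL=\sum_{\text{Lyndon }w}\ \sum_{m\ge1}\z_w^mL_m[h_w],
\]
where the ordinary Frobenius characteristic $\ch_{S_d}$ and $L_m[h_w]$ are evaluated at $(\x,\xb)$.
\end{prop}

\subsection{Step 1: the blocks of $Y$}

Fix $T\in\{B,D\}$ and a shape $\lambda$, and put $r=n-|\lambda|$ and $m_d=m_d(\lambda)$. Let $Y_\lambda$ be the flat with zero block $\{1,\dots,r\}$ whose blocks are consecutive intervals of equal coordinates, in increasing order of size. With $\pm S_d=\{\pm1\}\times S_d\le B_d$, its stabilizer in $B_n$ is
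\[
K_\lambda=B_r\times\prod_d(\pm S_d)\wr S_{m_d}.
\]
Define two modules, graded by shapes:
\[
Z_r=\bigoplus_\eta E_\emptyset\,\C\cF(T_r)\,E_\eta,\qquad
R_d=\bigoplus_{\eta\vdash d}E_{(d)}\C\cF_dE_\eta .
\]
The first is a $B_r$-module. The second is a $\pm S_d$-module, with $-1$ acting on the summand $\eta$ by $(-1)^{\ell(\eta)-1}$.

\begin{lemma}\label{lem:blocks}
There is an isomorphism of graded $K_\lambda$-modules
\[
\bigoplus_XE_{Y_\lambda}AE_X\cong Z_r\otimes\bigotimes_dR_d^{\otimes m_d}.
\]
It respects the decompositions of both sides by flats. The graded characteristic of $R_d$ is $\sL_d^\od$.
\end{lemma}

\begin{proof}
The hyperplanes containing $Y_\lambda$ form the product of the arrangement of $T_r$ with one braid arrangement for each block. A flat $X\supseteq Y_\lambda$ is a choice of flat in each factor, and its shape is the union of their shapes. Corollary \ref{cor:local} identifies $E_{Y_\lambda}AE_X$, as a module for the stabilizer of $X$ in $K_\lambda$, with the corresponding tensor product. Summing over $X$ gives the isomorphism.

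By Proposition \ref{prop:typeA}, the space $(R_d\otimes U^{\otimes d})^{S_d}$ is a graded $GL(U)$-module with character $\sL_d$. The element $-1$ acts on its summand $\eta$ by $(-1)^{\ell(\eta)-1}\iota$. The invariants $R_d\U$ are therefore the weight spaces of the odd monomials.
\end{proof}

Let $\cG^T_q$ be the part of $\cG^T$ that comes from flats $X$ with zero block of size $q$. The module $E_\lambda AE_\mu$ is induced from the degree $\mu$ part of the module in Lemma \ref{lem:blocks}. The zero block of $X$ lies in the first factor. So the rules of Section \ref{sec:ch} give
\begin{equation}\label{eq:factor}
\cG^T_q=\mathcal Z^T_q\cdot\Exp\Big[\sum_{d\ge1}y_d\,\sL_d^\od\Big],
\end{equation}
where $\mathcal Z_q^T$ is the part of $\cG^T_q$ with $\lambda=\emptyset$. In particular $\mathcal Z_q^T$ does not involve $\y$.

\subsection{Step 2: counting faces}

\begin{lemma}\label{lem:zero}
We have $\mathcal Z^B_q=h_q(\x)\Exp[\sL^\ev]$ for $q\geq0$, and $\mathcal Z^D_q=\mathcal Z^B_q$ for $q\ge2$. Moreover $\mathcal Z_1^D=0$ and
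\[
\mathcal Z^D_0=\big(1-z_1h_1(\xb)\big)\Exp[\sL^\ev].
\]
\end{lemma}

\begin{proof}
Set every $y_d=1$. By (E1) and (E3), the series $\cG^T_q$ becomes the graded characteristic of the permutation modules on the faces whose supports have zero block of size $q$.

A face of $B_n$ records the weak order of the absolute values of the coordinates, together with their signs. Listing the blocks by increasing absolute value gives a composition $\alpha$ of $n-q$. The faces with given $q$ and $\alpha$ form one orbit, with stabilizer $B_q\times S_{\alpha_1}\times S_{\alpha_2}\times\cdots$ and characteristic $h_q(\x)h_\alpha(\x,\xb)$. Summing over $\alpha$ gives $h_q(\x)/(1-\sh)$.

A face of $D_n$ records the same data, with one exception. If the least absolute value is attained by a single coordinate, the sign of that coordinate ($+$, $-$ or $0$) is forgotten. So nothing changes for $q\ge2$, and $q=1$ does not occur. For $q=0$ and $\alpha_1=1$, the first factor $S_1$ of the stabilizer grows to $B_1$. This replaces the first factor $h_1(\x,\xb)$ by $h_1(\x)$. The sum for $q=0$ is thus
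\[
1+\frac{\sh-z_1h_1(\xb)}{1-\sh}=\frac{1-z_1h_1(\xb)}{1-\sh}.
\]

By \eqref{eq:pbw}, we have $1/(1-\sh)=\Exp[\sL^\ev]\Exp[\sL^\od]$. At $\y=1$, the right side of \eqref{eq:factor} is $\mathcal Z_q^T\Exp[\sL^\od]$. Cancelling $\Exp[\sL^\od]$ proves the lemma.
\end{proof}

\subsection{Step 3: sorting by Lyndon words}

Put $L^\od=\sum_mL_m^\od$ and $L^\ev=\sum_mL_m^\ev$. The next identity removes the minus sign in $\mathcal Z_0^D$. For a single alphabet, the substitution in its proof yields an identity of Adin, Heged\"us and Roichman \cite{AHR}; compare Elizalde's generating function proof \cite{Eli}.

\begin{lemma}\label{lem:key}
We have $\big(1-h_1(\xb)\big)\Exp[L^\ev]=\sum_{k\text{ even}}e_k[L^\od]$.
\end{lemma}

\begin{proof}
Let $u$ run over the monomials of $L^\ev$ and $u'$ over those of $L^\od$. By \eqref{eq:pbw},
\[
\prod(1-u)\prod(1-u')=1-h_1(\x)-h_1(\xb).
\]
Replacing each $x_j$ by $-x_j$ gives
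\[
\prod(1-u)\prod(1+u')=1+h_1(\x)-h_1(\xb).
\]
Average the two identities and divide by $\prod(1-u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A monomial of $\z_w^mL_m[h_w]$ is a product of $m$ monomials of $\z_wh_w$. It is odd exactly when an odd number of these are odd. So the odd and even parts of $\z_w^mL_m[h_w]$ are $\z_w^mL_m^\od[h_w^\od;h_w^\ev]$ and $\z_w^mL_m^\ev[h_w^\od;h_w^\ev]$. Both have degree $m|w|$ in $\x,\xb$. Proposition \ref{prop:typeA} now gives
\begin{align*}
\Exp[\sL^\ev]\Exp\Big[\sum_dy_d\sL_d^\od\Big]
&=\prod_w\prod_{m\ge1}\Exp\big[y_{m|w|}\z_w^mL_m^\od[h_w^\od;h_w^\ev]\big]\Exp\big[\z_w^mL_m^\ev[h_w^\od;h_w^\ev]\big]\\
&=\prod_w\Phi_w .
\end{align*}
The second equality expands each $\Exp$ and collects the exponents into partitions $\rho$ and $\tau$. Together with \eqref{eq:factor} and Lemma \ref{lem:zero}, this proves the formula in type $B$ and gives the terms with $q\geq2$ in type $D$.

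The remaining term is $\cG_0^D=(1-z_1h_1(\xb))\prod_w\Phi_w$. We have
\[
\Phi_1=\Exp\Big[\sum_my_mz_1^mL_m^\od\Big]\Exp\Big[\sum_mz_1^mL_m^\ev\Big],
\qquad
e_k[L^\od]=\sum_{\ell(\tau)=k}\prod_ie_{m_i(\tau)}[L_i^\od].
\]
So Lemma \ref{lem:key}, with all variables scaled by $z_1$, shows that $(1-z_1h_1(\xb))\Phi_1=\Psi$.
\end{proof}

\subsection{The split labels}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $R$ be a polynomial $GL(U)$-module of even degree with character $f$. Then $\theta$ and $\iota$ commute on $R$. On $U$, the eigenvalues of $\theta^r$ are $\bt^r$ and $(-\bt)^r$, and those of $\iota\theta^r$ are $\pm(\mathrm i\bt)^r$. Let $R_k$ be the $(-1)^k$-eigenspace of $\iota$, with projector $\frac12(1+(-1)^k\iota)$. Then
\[
\sum_{j\geq0}u^j\tr(\theta\mid\Sym^jR_k)=\exp\sum_{r\geq1}\frac{u^r}r\tr(\theta^r\mid R_k)=\Omega_k(f;u).
\]
By Proposition \ref{prop:typeA} and the proof of Lemma \ref{lem:blocks}, the space $R_d\U$ is a direct sum of such eigenspaces when $d$ is even. There is one for each pair $(w,m)$ with $m|w|=d$, and it has $f=L_m[h_w]$ and $k=m\ell(w)+1$. Hence
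\begin{equation}\label{eq:theta}
\sum_{j\geq0}y_d^{\,j}\tr\big(\theta\mid\Sym^j(R_d\U)\big)=\prod_{m|w|=d}\Omega_{w,m}^\od,
\end{equation}
where the trace is graded by $\z$.

If $\lambda$ is split, then $Y_\lambda$ has sign $+$ and $K_\lambda\le D_n$. So $\bigoplus_\mu N^+_{\lambda\mu}$ is induced from the module in Lemma \ref{lem:blocks}, with $r=0$. Lemma \ref{lem:delta} and \eqref{eq:theta} give \eqref{eq:split1}.

Now let $\mu$ be split. If $N^+_{\lambda\mu}\neq0$, then $r$ and all parts of $\lambda$ are even. The module $N^+_{\lambda\mu}$ is induced from
\[
K_\lambda\cap D_n=D_r\times\prod_d(\pm S_d)\wr S_{m_d},
\]
acting on the sum of the $E_{Y_\lambda}AE_X$ with $X$ in the orbit $\mu+$. A flat $X\supseteq Y_\lambda$ of shape $\mu$ has sign $+$ exactly when $r=0$ or its component in the zero block of $Y_\lambda$ has sign $+$. So the left side of \eqref{eq:split2} equals $\mathcal Z^+\prod\Omega^\od_{w,m}$, where $\mathcal Z^+$ does not involve $\y$. Here and below, $w$ has only even letters.

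Set $\y=1$. The faces with support in $\mu+$ form one $D_n$-orbit for each $\alpha\sim\mu$, with stabilizer $\prod_iS_{\alpha_i}$. The corresponding space $N\U$ is $\bigotimes_i\Sym^{\alpha_i}U$. So the left side of \eqref{eq:split2} becomes
\[
\Big(1-\sum_{i\geq2\text{ even}}z_ih_i(\bt,-\bt)\Big)^{-1}.
\]
In the product $\Omega^\od_{w,m}\Omega^\ev_{w,m}$ at $\y=1$, the terms involving $\mathrm i$ cancel. So $\prod\Omega^\od_{w,m}\Omega^\ev_{w,m}$ becomes $\Exp[\sL]$ evaluated at $\x=\bt$, $\xb=-\bt$ and $z_1=z_3=\dots=0$. By \eqref{eq:pbw} this is the same series. Hence $\mathcal Z^+=\prod\Omega^\ev_{w,m}$.
\end{proof}

\subsection{Centralizers}\label{sec:centralizers}

The centralizer in $B_k$ of a negative $k$-cycle $c$ is the cyclic group $C_{2k}=\langle c\rangle$. Write $k=2^lk'$ with $k'$ odd, and $\zeta_j=e^{2\pi\mathrm i/j}$. Define linear characters of $C_{2k}$ by
\[
\varphi_k^B(c)=\zeta_{2k'},\qquad\varphi_k^D(c)=-\zeta_{2k}.
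\]

\begin{lemma}\label{lem:negative}
We have $\ch\varphi_k^D=L_k^\od$. If $Q_k=\ch\varphi_k^B$ and $Q=\sum_{k\geq1}Q_k$, then
\[
\sum_{j\geq0}e_j[Q]=\Exp[L^\ev].
\]
\end{lemma}

\begin{proof}
The group $C_{2k}$ acts freely on $\{\pm1,\dots,\pm k\}$, and $c^k=-1$. So an element $g$ of odd order $d$ has $p_g=a_d^{k/d}$, and an element of order $2d$ has $p_g=b_d^{k/d}$. Replacing each $x_j$ by $-x_j$ sends $a_d$ to $-b_d$ for odd $d$ and fixes $a_d$ for even $d$. Hence
\begin{align*}
L_k^\od&=\frac1{2k}\sum_{d\mid k'}\mob(d)\big(a_d^{k/d}-(-b_d)^{k/d}\big),\\
L_k^\ev&=\frac1{2k}\sum_{d\mid k'}\mob(d)\big(a_d^{k/d}+(-b_d)^{k/d}-2a_{2d}^{k/2d}\big),
\end{align*}
where the last term is omitted when $k$ is odd.

The values of a faithful character on the elements of order $j$ sum to $\mob(j)$. The character $\varphi_k^D$ is a faithful character times $\delta$, and multiplying by $\delta$ replaces each $b_d$ by $-b_d$ in \eqref{eq:ch}. This gives $\ch\varphi_k^D=L_k^\od$.

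Write $C_{2k}=C_{2^{l+1}}\times C_{k'}$. The character $\varphi_k^B$ is faithful on the second factor. On the first factor it is $-1$ on the generators and $1$ elsewhere. For $d\mid k'$, its values on the elements of order $d$ sum to $\mob(d)$. For $0\le j\le l$, its values on the elements of order $2^{j+1}d$ sum to $2^j\mob(d)(-1)^{k/2^jd}$. Therefore
\[
Q_k=\frac1{2k}\sum_{d\mid k'}\mob(d)\Big(a_d^{k/d}+\sum_{j=0}^l2^j\,(-b_{2^jd})^{k/2^jd}\Big).
\]
Plethysm with $p_2$ doubles the subscripts of the $a_d$ and $b_d$. So $Q_k=L_k^\ev$ for odd $k$, and $Q_k-p_2[Q_{k/2}]=L_k^\ev$ for even $k$. Thus $Q=L^\ev+p_2[Q]$. Since $1+u=(1-u^2)/(1-u)$, we conclude that $\sum_je_j[Q]=\Exp[Q]/\Exp[p_2[Q]]=\Exp[L^\ev]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
The statement passes to direct products. It holds for symmetric groups \cite{DPR1}, dihedral groups \cite{DPR2} and all groups of rank at most eight \cite[Theorem 1]{BDPR}. So let $W=T_n$ with $T\in\{B,D\}$.

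An element $c\in B_n$ with fixed space $Y_\lambda$ has positive cycles of lengths $\lambda$ and negative cycles of lengths $\tau$, for some $\tau\vdash r$. It lies in $D_n$ if and only if $\ell(\tau)$ is even. With the positive cycles chosen in $S_n$, its centralizer is
\[
C_{B_n}(c)=\prod_kC_{2k}\wr S_{m_k(\tau)}\times\prod_d(\pm C_d)\wr S_{m_d}\ \le\ K_\lambda .
\]
Define a linear character $\varphi_c$ of this group as follows. On each $C_{2k}$ it is $\varphi_k^T$, and on each $S_{m_k(\tau)}$ it is the sign. It sends a generator of each $C_d$ to $\zeta_d$ and the element $-1$ of each $\pm C_d$ to $(-1)^{d-1}$. It is trivial on each $S_{m_d}$.

Take $X=V$ in Lemma \ref{lem:blocks}, which amounts to setting $z_1=1$ and the other $z_i$ to zero. The relevant summand of $R_d$ has $S_d$-characteristic $L_d$, and $-1$ acts on it by $(-1)^{d-1}$. So it is induced from the above character of $\pm C_d$.

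By Lemmas \ref{lem:zero}, \ref{lem:key} and \ref{lem:negative}, the relevant summand of $Z_r$ has characteristic
\[
\sum_\tau\prod_ke_{m_k(\tau)}\big[\ch\varphi_k^T\big].
\]
The sum is over all $\tau\vdash r$ in type $B$, and over those of even length in type $D$. By the rules of Section \ref{sec:ch}, each term is the characteristic of the representation of $B_r$ induced from the above character of $\prod_kC_{2k}\wr S_{m_k(\tau)}$. Hence
\begin{equation}\label{eq:local}
E_{Y_\lambda}AE_V\cong\bigoplus_\tau\Ind_{C_{B_n}(c)}^{K_\lambda}\varphi_c ,
\end{equation}
with one $c$ for each such $\tau$.

In type $B$, induce \eqref{eq:local} to $W$. In type $D$, suppose first that $\lambda$ is not split. Each $c$ then has a negative cycle or a positive cycle of odd length, so $C_{B_n}(c)\not\le D_n$. Its $B_n$-class is therefore a single $D_n$-class. By Mackey's formula, the restriction of its term in \eqref{eq:local} to $K_\lambda\cap D_n$ is induced from $C_{D_n}(c)$. Now induce to $D_n$.

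If $\lambda$ is split, then $K_\lambda\le D_n$ and only $\tau=\emptyset$ occurs. Inducing \eqref{eq:local} gives the claim for $\lambda+$, and conjugating by a sign change gives it for $\lambda-$.

In all cases, the statement for $\OS_{[Y]}$ follows by tensoring \eqref{eq:local} with $\det_{V/Y_\lambda}$ before inducing, and using \eqref{eq:os}.
\end{proof}

\section{Generalizations}\label{sec:general}

Corollary \ref{cor:local} reduces the computation of \eqref{eq:mult} to irreducible $W$. For a dihedral group, Theorem \ref{thm:LS} covers $X=V$. Every other nonzero $E_YAE_X$ is the one-dimensional character $\det_{X/Y}$, by Lemma \ref{lem:trace}. This leaves $H_3$, $H_4$, $F_4$, $E_6$, $E_7$ and $E_8$.

For these groups, and indeed for all $W$, an elementary trace computation gives the multiplicities without reference to poset homology. Let $S$ be the set of simple reflections. For $J\subseteq S$, let $\Pi_J$ be the corresponding simple roots, and let $F_J$ be the face of the fundamental chamber with stabilizer $W_J$. Let $m_J(Y)$ be the number of faces in the orbit of $F_J$ that lie in $Y$. For $I\subseteq J$, put
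\[
\mathcal D_{I,J}=\{d\in W:\ d\,\Pi_I=\Pi_I\text{ and every root in }d\,\Pi_J\text{ is positive}\}.
\]

\begin{prop}\label{prop:uniform}
For every character $\chi$ of $W$, every orbit $[X]$ and every $J\subseteq S$,
\[
\sum_{[Y]}m_J(Y)\,\big\langle\chi,\,E_{[Y]}AE_{[X]}\big\rangle
=\sum_{\substack{I\subseteq J\\ \sigma(F_I)\in[X]}}\ \sum_{d\in\mathcal D_{I,J}}\frac1{|W_I|}\sum_{u\in W_I}\chi(du).
\]
With one $J$ chosen for each orbit $[\sigma(F_J)]$, this system is triangular with nonzero diagonal. It therefore determines all the multiplicities \eqref{eq:mult}.
\end{prop}

\begin{proof}
Let $f_J$ be the sum of the faces in the orbit of $F_J$. By (E2), it is congruent to $\sum_{[Y]}m_J(Y)E_{[Y]}$ modulo the radical. The characters of $W$ are real, so the left side equals
\[
\frac1{|W|}\sum_{g\in W}\chi(g)\tr(f_Jg\mid AE_{[X]}).
\]
By (E3), the trace counts the pairs $(F',F)$ with $F'\in WF_J$, $\sigma(F)\in[X]$ and $F'\cdot gF=F$.

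Conjugating, we may take $F=F_I$, with weight $1/|W_I|$ in place of $1/|W|$. Then $F'=F_J$, $I\subseteq J$, and $g$ stabilizes $\sigma(F_I)$. By Howlett's decomposition of the normalizer of $W_I$ \cite{How}, we can write $g=d^{-1}u$ uniquely with $d\,\Pi_I=\Pi_I$ and $u\in W_I$. The condition $F_J\cdot d^{-1}F_I=F_I$ says that each root in $\Pi_J\setminus\Pi_I$ is positive on $d^{-1}F_I$. This is equivalent to $d\in\mathcal D_{I,J}$. Since $\chi(d^{-1}u)=\chi(du^{-1})$, the formula follows.

Finally, $m_J(Y)$ is nonzero exactly when $Y$ contains a flat in the orbit of $\sigma(F_J)$. This gives the triangularity.
\end{proof}

Solving this system introduces signs, so for the exceptional groups it is weaker than Theorem \ref{thm:main}. We leave the following question open.

\begin{question}
Is there a cancellation-free formula for the characters $E_{[Y]}AE_{[X]}$, or even for the Cartan invariants, that is uniform across all finite Coxeter groups?
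\end{question}

\end{document}
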